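\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\bm{e}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Nt}{\mathcal{N}}
\newcommand{\IT}{\mathscr{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\err}{\operatorname{err}}
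\newcommand{\cl}{\operatorname{cl}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{A continuum of Banach spaces of genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46B15, 46B03, 46B20, 46B42, 46B45, 05C65}
\keywords{uniqueness, unconditional basis, genus, complemented subspace, random hypergraph}

\begin{abstract}
A Banach space with an unconditional basis has genus $n$ if, up to isomorphism, it has exactly $n$ infinite-dimensional complemented subspaces with an unconditional basis, and in each of them that basis is unique up to equivalence and permutation. The known spaces of finite genus arise from Hilbert spaces by repeatedly forming $c_0$-sums and $\ell_1$-sums. Whether there are others is a problem that goes back to the 1985 \emph{Memoir} of Bourgain, Casazza, Lindenstrauss and Tzafriri. We solve it by constructing continuum many pairwise non-isomorphic spaces of genus two, none of which is such an iterated sum. Their duals also have genus two, while their $c_0$-sums fail to have a unique unconditional basis.
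\end{abstract}

\maketitle

\section{Introduction and background}\label{sect:intro}
\noindent
An unconditional basis makes a Banach space into an atomic lattice, and one would like to know when the space determines that lattice. A space is said to have a \emph{UTAP unconditional basis} if it has a normalized unconditional basis and any two such bases are equivalent up to a permutation. If permutations are not allowed, the only examples are $c_0$, $\ell_1$ and $\ell_2$ (\cite{LP,LZ}). Once they are allowed, the finite direct sums of these three spaces join the list (\cite{EW}). So do $c_0(\ell_1)$, $c_0(\ell_2)$, $\ell_1(c_0)$, $\ell_1(\ell_2)$ and their complemented subspaces with an unconditional basis, as Bourgain, Casazza, Lindenstrauss and Tzafriri proved in \cite{BCLT}.

The \emph{Memoir} \cite{BCLT} also contains an example of a different kind, the $2$-convexified Tsirelson space. Later additions include Tsirelson's space and some Nakano spaces (\cite{CK98}), many infinite direct sums of quasi-Banach spaces (\cite{AAsums}), and the convexifications of Gowers' space (\cite{AAfew}). These results leave little room for a classification of all the spaces with a UTAP unconditional basis. However, the spaces of Tsirelson and Gowers have infinitely many non-isomorphic subspaces spanned by subbases, and a more restricted classification problem has survived.

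A Banach space with an unconditional basis has \emph{genus $n$} if it has exactly $n$ isomorphism types of infinite-dimensional complemented subspaces with an unconditional basis, and all of them have a UTAP unconditional basis. Let $\IT$ be the smallest class that contains the separable Hilbert spaces and is closed under finite and countable direct sums in the sense of $c_0$ and of $\ell_1$. The spaces of genus one are $c_0$, $\ell_1$ and $\ell_2$, and the known spaces of genus two are
\begin{equation}\label{eq:four}
\Big(\bigoplus_n \ell_2^n\Big)_{c_0},\quad
\Big(\bigoplus_n \ell_1^n\Big)_{c_0},\quad
\Big(\bigoplus_n \ell_2^n\Big)_{\ell_1},\quad
\Big(\bigoplus_n \ell_\infty^n\Big)_{\ell_1}.
\end{equation}
The problem of classifying the spaces of finite genus goes back to \cite{BCLT}. It was taken up by Casazza and Lammers \cite{CL}, who identified genus two as the critical case. In its expected form it reads as follows.

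\begin{question}\label{q:genus}
Is every Banach space of finite genus isomorphic to a member of $\IT$? Are the spaces in \eqref{eq:four} the only ones of genus two?
\end{question}

We answer both questions in the negative, over either scalar field.

\begin{theorem}\label{thm:main}
There are continuum many pairwise non-isomorphic Banach spaces $X$, each with a normalized $1$-unconditional shrinking basis $\EE$, with the following properties.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Every normalized complemented unconditional basic sequence in $X$ is either equivalent to the unit vector basis of $c_0$ or permutatively equivalent to $\EE$. The space $X$ has genus two.
\item The same holds for $X^*$, with $\ell_1$ and the dual basis in place of $c_0$ and $\EE$.
\item Neither $X$ nor $X^*$ is isomorphic to a member of $\IT$.
\end{enumerate}
\end{theorem}

Thus even the list of spaces of genus two is uncountable. The examples also bear on the problem of infinite direct sums studied in \cite{BCLT,CK99,AAsums}. Casazza and Kalton \cite{CK99} showed that uniqueness of unconditional basis need not pass from a space to its $c_0$-sum. We will see that this failure already occurs in genus two.

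The construction must reconcile two demands. To have only two subbases, every large set of coordinates must contain a copy of the whole basis. This is a Ramsey property, and it produces many operators. To have no other complemented unconditional basic sequences, the space must have few operators. We meet the first demand by placing copies of a finite structure on the edges of a sparse random hypergraph, in the manner of Erd\H{o}s and Hajnal \cite{EH} and Ne\v{s}et\v{r}il and R\"odl \cite{NR}. We meet the second with the coding of Maurey and Rosenthal \cite{MR}, as developed by Gowers and Maurey \cite{GM,G}. Our coding records the position of a functional inside a copy of the finite structure, but not the copy itself. Moving copies around is therefore a bounded operation, while mixing positions is not.

The usual route to uniqueness starts from the fact that the space is anti-Euclidean (see \cite{CK98} and \cite[Section 3]{AAsums}). We do not need this property; Proposition~\ref{prop:reduction} takes its place.

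Section~\ref{sect:term} fixes the terminology, and Section~\ref{sect:prelim} contains the combinatorial tools. In Section~\ref{sect:space} we define $X$ and describe its subbases. Section~\ref{sect:operators} deals with positive operators on $X$. In Section~\ref{sect:complemented} we prove that every normalized complemented unconditional basic sequence in $X$ is equivalent to a subbasis. Section~\ref{sect:appl} gathers the consequences.

\section{Terminology}\label{sect:term}
\noindent
We write $[n]=\{1,\dots,n\}$, and $\one_A$ for the indicator function of a set $A$. The unit vectors of a sequence space are denoted by $\ee_\xi$. A measure $\mu$ on a countable set is identified with its density and with the functional $x\mapsto\sum_\xi\mu(\xi)x(\xi)$. Its mass is $\norm{\mu}_1$, and $\mu\wedge\mu'$ is the pointwise minimum. A \emph{subprobability} is a positive measure of mass at most $1$.

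An unconditional basic sequence is \emph{complemented} if its closed linear span is. We say that it \emph{embeds} in an unconditional basis if it is equivalent to a permutation of a subbasis. Two unconditional bases that embed in each other are permutatively equivalent. This is the Schr\"oder--Bernstein principle for unconditional bases (\cite[Proposition 2.11]{W}; see \cite[Section 3]{AAsums} for its history). The \emph{fundamental function} of a basis $(x_\xi)$,
\[
\varphi(n)=\sup_{|A|\le n}\Big\lVert\sum_{\xi\in A}x_\xi\Big\rVert,
\]
is invariant, up to a constant, under permutative equivalence.

\section{Preliminary results}\label{sect:prelim}

\subsection{Sparse Ramsey hypergraphs}
Throughout, we use the same symbol for an injection and for its range.

\begin{lemma}\label{lem:random}
There is a nondecreasing function $\Phi\colon\NN\to\NN$ such that, whenever $N\ge\Phi(r)$, there is a finite family $\HH$ of injections from $[r]$ into $[N]$ with the following properties for every $a\in[r]$.
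\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $D\subseteq[r]$, $|D|=a$, $Z\subseteq[N]$ and $|Z|\ge N^{1-1/(4a)}$, then $e(D)\subseteq Z$ for some $e\in\HH$.
\item If $Z\subseteq[N]$, $|Z|\le 2N^{1-1/(8a)}$ and $\emptyset\ne\FF\subseteq\HH$, then
\[
\sum_{e\in\FF}|Z\cap e|<|Z|+16a|\FF|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be large compared with $r$, and take $\lfloor N^{3/2}\rfloor$ independent, uniformly distributed injections. Given $D$ and $Z$ as in (i), each of them maps $D$ into $Z$ with probability at least $(|Z|/2N)^a\ge 2^{-r}N^{-1/4}$. So (i) fails with probability at most $2^{r+N}\exp(-2^{-r-1}N^{5/4})$.

If (ii) fails with $|Z|=z$ and $|\FF|=t$, then $1\le z\le rt$, and some $z+16at$ of the $rt$ values taken by the members of $\FF$ lie in $Z$. For given $a$, $z$ and $t$ this has probability at most
\[
\binom Nz N^{3t/2}2^{rt}\Big(\frac zN\Big)^{z+16at}
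\le 3^zN^{3t/2}2^{rt}\big(2N^{-1/(8a)}\big)^{16at}
\le\big(2^{19r}N^{-1/2}\big)^t.
\]
The sum of these bounds over $a\le r$, $t\ge1$ and $z\le rt$ tends to $0$ as $N\to\infty$.
\end{proof}

We may assume that $\Phi(r)\ge(4r^{r^2+10})^{16r}$. Call a sequence of integers $(N_k)_{k\ge0}$ \emph{admissible} if $N_0\ge32$ and $N_k\ge\Phi(N_{k-1})$ for $k\ge1$. Fix such a sequence and put $E_k=[N_k]$. For $k\ge1$ let $\HH_k$ be a family of injections from $E_{k-1}$ into $E_k$ given by Lemma~\ref{lem:random}. Its members are the \emph{edges} of $E_k$. For $0\le s<k$ set
\[
h_s=2^{s^2},\quad d_s=32N_s,\quad \kappa_k=N_{k-1}^{k^2+10},\quad
\nu_{k,s}=\big\lfloor N_k^{1-1/(8N_s)}\big\rfloor .
\]
The growth of $\Phi$ gives, for $1\le s<k$,
\begin{equation}\label{eq:gap}
\kappa_k\,\nu_{k,s-1}\le\kappa_kN_k^{1-1/(4N_s)}\le\nu_{k,s},
\end{equation}
and, for $0\le s<k$,
\begin{equation}\label{eq:small}
\max\{2^sh_s,\,d_s,\,N_{k-1}\}\le\kappa_k\le\nu_{k,0}.
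\end{equation}
These two estimates will often be used without mention.

A set $Z\subseteq E_k$ is \emph{$s$-closed} if every edge is either contained in $Z$ or meets $Z$ in at most $d_s$ points. Sets with at most $d_s$ points are $s$-closed, and so are intersections of $s$-closed sets. Hence every set has an \emph{$s$-closure}. Closures of this kind are familiar from the theory of sparse random graphs (\cite{SS}).

\begin{lemma}\label{lem:sparse}
Let $0\le s<k$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Two distinct edges of $E_k$ share fewer than $32$ points.
\item If $L\subseteq Z\subseteq E_k$, $|Z|\le2\nu_{k,s}$ and $|L|\le d_s$, there are pairwise disjoint sets $Z_e\subseteq(Z\setminus L)\cap e$, $e\in\HH_k$, with $|(Z\cap e)\setminus Z_e|\le d_s$.
\item If $2N_{k-1}|Z|\le\nu_{k,s}$, the $s$-closure of $Z$ has at most $2N_{k-1}|Z|$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
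(a) Apply Lemma~\ref{lem:random}(ii) with $a=1$ to the intersection of the two edges.

(b) Given a nonempty $\FF\subseteq\HH_k$, let $Z'=Z\cap\bigcup\FF$. Then
\[
\sum_{e\in\FF}(|Z\cap e|-d_s)\le|Z'|-d_s\le|Z'\setminus L|.
\]
This is trivial if $|\FF|=1$, and otherwise it follows from Lemma~\ref{lem:random}(ii) with $a=N_s$. Now apply Hall's marriage theorem \cite{Hall} to the family in which each set $(Z\setminus L)\cap e$ is repeated $\max\{|Z\cap e|-d_s,0\}$ times.

(c) Let $r=N_{k-1}$ and $p=|Z|>0$. Add to $Z$, one at a time, edges that are not contained in the current set and meet it in more than $d_s$ points. If $p$ steps were possible, we would reach a set $Z'$ that contains $p$ edges and satisfies $|Z'|\le p+p(r-d_s)\le\nu_{k,s}$. Lemma~\ref{lem:random}(ii) would then give $rp<p+p(r-d_s)+pd_s/2$, which is false. So the process reaches an $s$-closed set in fewer than $p$ steps.
\end{proof}

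\subsection{Cells and ownership}
The index set of our space will be
\[
\Omega=\{(k,i,v)\colon k\ge0,\ i\in\NN,\ v\in E_k\}.
\]
The maps $v\mapsto(k,i,v)$ are the \emph{components} of level $k$. A \emph{cell} of level $j$ is a word $Q=Ue_ke_{k-1}\cdots e_{j+1}$, where $U$ is a component of level $k\ge j$ and $e_l\in\HH_l$. By composition it defines an injection of $E_j$ into $\Omega$. We denote by $\QQ_j$ the set of cells of level $j$. We write $Q\preceq R$ if $Q=R\omega$ for some word $\omega$ of edges, possibly empty. The cells above a given cell form a finite chain. By Lemma~\ref{lem:sparse}(a), incomparable cells share fewer than $32$ points.

Cells overlap heavily. The next lemma shows that on sparse sets they behave as if they were nested or disjoint, with a loss that does not accumulate from level to level.

\begin{lemma}\label{lem:owner}
Let $s\ge0$ and $A\subseteq\Omega$. Suppose that each cell $R$ is given a \emph{core} $G_R\subseteq R$, and that $|(A\cap R)\setminus G_R|\le\nu_{k,s}$ whenever $R\in\QQ_k$ and $k>s$. Then there are pairwise disjoint sets $O_R\subseteq A\cap G_R$, whose points we call \emph{owned} by $R$, with the following property. For every cell $Q$ there is a set $L_Q$ with $|L_Q|\le d_s$ such that, for $\xi\in(A\cap Q)\setminus L_Q$:
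\begin{enumerate}[label=(\roman*),leftmargin=*]
\item if $\xi\in G_R$ for some $R\succeq Q$, then the largest such $R$ owns $\xi$;
\item otherwise, $\xi$ is either unowned or owned by a cell below $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Going down from the components, we attach to each cell $R$ two disjoint subsets of $A\cap R$: the set $H_R$ of points \emph{handed} to $R$, and the set $L_R$. For a component, put $H_R=A\cap R$ and $L_R=\emptyset$. Suppose that $H_R$ and $L_R$ are defined, with $R\in\QQ_k$. Put
\[
O_R=H_R\cap G_R,\qquad Z=(H_R\setminus G_R)\cup L_R.
\]
If $k>s$, then $|Z|\le2\nu_{k,s}$. Lemma~\ref{lem:sparse}(b) gives pairwise disjoint sets $H_{Re}\subseteq(H_R\setminus G_R)\cap Re$ such that $L_{Re}:=(Z\cap Re)\setminus H_{Re}$ has at most $d_s$ points. If $1\le k\le s$, take $H_{Re}=\emptyset$ and $L_{Re}=Z\cap Re$, which has at most $N_s\le d_s$ points.

The sets $H_R$ attached to incomparable cells are disjoint, and owned points are not handed down. So the sets $O_R$ are pairwise disjoint. By induction, a point of $(A\cap Q)\setminus L_Q$ is handed down the chain of cells $R\succeq Q$ until it first falls into a core, where it becomes owned. If this never happens, the point lies in $H_Q\setminus G_Q$.
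\end{proof}

Taking $G_R=R$ for the cells of level at most $j$, and $G_R=\emptyset$ for the others, we obtain the following.

\begin{corollary}\label{cor:pieces}
Let $j\ge s$, and suppose that $A\subseteq\Omega$ has at most $\nu_{k,s}$ points in each cell of level $k>j$. Then there are pairwise disjoint sets $O_R\subseteq A\cap R$, indexed by the cells of level at most $j$, with the following property. For each cell $Q$ of level at most $j$, all but $d_s$ points of $A\cap Q$ lie in a single one of these sets, which is $O_Q$ if $Q\in\QQ_j$.
\end{corollary}

We call the sets $O_R$ the \emph{$j$-pieces} of $A$. If $R\in\QQ_j$ and $R(v)\in O_R$, we say that the point $R(v)$ has \emph{position} $v$. A point has at most one position.

\section{The space and its subbases}\label{sect:space}
\noindent
A \emph{label} of \emph{scale} $s\ge1$ is a triple $\gamma=(s,k,B)$ with $k\ge s+2$, $B\subseteq E_k$ and $|B|\le\nu_{k,s}$. For a scalar function $x$ on $\Omega$ put
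\[
\norm{x}_\gamma=\frac{h_s}{\nu_{k,s}}\sup_{Q\in\QQ_k}\sum_{v\in B}|x(Q(v))|,
\]
and let $\norm{x}_{(s)}$ be the supremum of $\norm{x}_\gamma$ over the labels of scale $s$. We have
\begin{equation}\label{eq:negl}
\norm{x}_{(s)}\le h_s\norm{x}_\infty,\qquad
\frac{h_s\,\nu_{k,s-1}}{\nu_{k,s}}\le2^{-s},\qquad
\sum_{0\le s'<s}h_{s'}\le2h_{s-1}.
\end{equation}
The middle inequality says that at scale $s$ any $\nu_{k,s-1}$ points of a cell of level $k$ contribute at most $2^{-s}\norm{x}_\infty$.

The scales will be combined through a norming set of mixed Tsirelson type (cf.\ \cite{AD}). A \emph{template} is a finite formal sum $f=\sum_sc_s\gamma_s$, where $\gamma_s$ is a label of scale $s$ and $c_s\in(0,1]$ is rational. It acts as the seminorm
\[
f(x)=\sum_sc_s\norm{x}_{\gamma_s}.
\]
Its \emph{range} $\ran f$ is the smallest interval containing its scales, and $f<g$ means $\ran f<\ran g$. A \emph{restriction} of $f$ is obtained by deleting some terms and replacing the sets $B$ in the remaining labels by subsets.

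Put $w_j=2^{2^j}$, $l_0=2$, and $l_j=w_{j+1}\,l_{j-1}^{\,2^{j+1}+1}$ for $j\ge1$. Let $J_1$ and $J_2$ be disjoint infinite sets of even positive integers. Consider the finite sequences $(I_u,f_u,j_u)_{u=1}^n$, where $I_u$ is a finite interval of scales, $f_u$ is a template and $j_u\in\NN$. There are countably many, so there is an injection $\chi$ from them into $J_2$ whose value on such a sequence exceeds $j_n$ and $\max I_n$.

Let $K$ and $K_j$, $j\ge1$, be the smallest sets of templates such that:
\begin{enumerate}[label=(K\arabic*),leftmargin=*]
\item $K$ contains $0$, all labels and all the sets $K_j$, and each $K_j$ is closed under restrictions.
\item If $j$ is even, $n\le l_j$ and $f_1<\dots<f_n$ belong to $K$, then $w_j^{-1}\sum_uf_u\in K_j$.
\item If $p$ is odd and $(I_u,f_u,j_u)_{u=1}^n$ is $p$-special, then $w_p^{-1}\sum_uf_u\in K_p$.
\end{enumerate}
Here \emph{$p$-special} means that $n\le l_p$, $I_1<\dots<I_n$, $\ran f_u\subseteq I_u$, $f_u\in K_{j_u}$, $j_1\in J_1$, $w_{j_1}\ge l_p^2$, and $j_{u+1}=\chi((I_i,f_i,j_i)_{i\le u})$ for $u<n$. Every member of $K_j$ has the form $w_j^{-1}\sum_{u\le n}f_u$ with $n\le l_j$ and $f_1<\dots<f_n$ in $K$.

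\begin{definition}
The space $X$ is the completion of $c_{00}(\Omega)$ under the norm
\[
\norm{x}=\max\Big\{\norm{x}_\infty,\ \sup_{f\in K}f(x)\Big\}.
\]
\end{definition}

Clearly,
\begin{equation}\label{eq:sandwich}
\sup_s\norm{x}_{(s)}\le\norm{x}\le\max\Big\{\norm{x}_\infty,\ \sum_s\norm{x}_{(s)}\Big\}.
\end{equation}
So the unit vectors form a normalized $1$-unconditional basis $\EE$ of $X$. It also follows that
\begin{equation}\label{eq:light}
\norm{\one_A}<h_s\quad\Longrightarrow\quad|A\cap Q|<\nu_{k,s}\ \text{ for all }Q\in\QQ_k,\ k\ge s+2.
\end{equation}
Relabeling the components identifies $\Omega$ with the disjoint union of $N$ copies of itself. The norm of a vector then lies between the maximum and the sum of the norms of its $N$ parts. Consequently, \emph{if an unconditional basis splits into finitely many subbases that embed in $\EE$, then it embeds in $\EE$}.

\begin{lemma}\label{lem:growth}
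\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The fundamental function of $\EE$ satisfies $h_{k-2}\le\varphi(N_k)\le2h_{k-2}$ for $k\ge3$.
\item For every $M$ there is $C_M$ such that $\norm{\one_{D_1\cup\dots\cup D_n}}\le C_Mn^{1/5}$ whenever the sets $D_i$ are finite and $\norm{\one_{D_i}}\le M$. In particular, $\varphi(n)=O(n^{1/5})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A cell of level $k$ gives the lower bound. If $|A|\le N_k$, then $\norm{\one_A}_{(s)}\le2^{-s}$ for $s\ge k-1$ by \eqref{eq:small} and \eqref{eq:negl}. This gives the upper bound.

(b) Choose $s_1\ge1$ with $h_{s_1}>M$, and let $t\ge s_1+2$ be least with $\kappa_{t+2}\ge n$. If $s\ge t$ and $k\ge s+2$, then by \eqref{eq:light} the union has at most $n\nu_{k,s_1}\le\nu_{k,s-1}$ points in each cell of level $k$. So its norm is at most $2h_{t-1}$. Finally, either $t=s_1+2$ or $h_{t-1}^5\le\kappa_{t+1}<n$.
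\end{proof}

\begin{proposition}\label{prop:subbases}
Let $A\subseteq\Omega$ be infinite. If $A$ contains cells of arbitrarily large level, then $(\ee_\xi)_{\xi\in A}$ is permutatively equivalent to $\EE$. Otherwise it is equivalent to the unit vector basis of $c_0$.
\end{proposition}

\begin{proof}
Suppose that $A$ contains no cell of level $j\ge1$. Let $s\ge j$ and $k\ge s+2$. By Lemma~\ref{lem:random}(i) with $a=N_s$, any $N_k^{1-1/(4N_s)}$ points of a cell of level $k$ contain a cell of level $s$, and hence one of level $j$. So $A$ has fewer points than this in each cell of level $k$, and \eqref{eq:gap} gives $\norm{\one_A}_{(s)}\le2^{-s}$. By \eqref{eq:sandwich}, the finite subsets of $A$ have uniformly bounded norms. Thus $(\ee_\xi)_{\xi\in A}$ is equivalent to the basis of $c_0$.

In the other case, enumerate the components as $(U_i)$. Choose cells $Q_i\subseteq A$, lying in distinct components, such that $Q_i$ has the level of $U_i$. Given $x\in c_{00}(\Omega)$, define $y$ on $\bigcup_iQ_i$ by $y(Q_i(v))=x(U_i(v))$. Clearly $\norm{x}_\gamma\le\norm{y}_\gamma$ for every label $\gamma$. A cell $Q\in\QQ_k$ meets at most one $Q_i$. Either $Q=Q_i\omega$, in which case $y\circ Q=x\circ U_i\omega$, or $|Q\cap Q_i|\le N_{k-1}$. Hence
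\[
\norm{y}_\gamma\le\norm{x}_\gamma+2^{-s}\norm{x}_\infty
\]
for $\gamma$ of scale $s$, and so $\norm{x}\le\norm{y}\le2\norm{x}$. The Schr\"oder--Bernstein principle finishes the proof.
\end{proof}

Both cases occur, since a set with one point in each component contains no cell. They exclude each other because $\varphi$ is unbounded.

\section{Positive operators}\label{sect:operators}

\subsection{Rapidly increasing sequences}
The two lemmas in this subsection adapt the method of Schlumprecht \cite{S} and of Gowers and Maurey \cite{GM} to our setting.

A \emph{profile} is a bounded nonnegative function $z$ on the labels that is nondecreasing in the set $B$ and vanishes outside finitely many scales. Ranges and the order $<$ are defined as for templates. For $f=\sum_sc_s\gamma_s$ put $f(z)=\sum_sc_sz(\gamma_s)$, and let $\norm{z}_K=\sup_{f\in K}f(z)$.

Given $x\in c_{00}(\Omega)$ and a finite interval $I$ of scales, let $Ix$ be the profile that equals $\norm{x}_\gamma$ when the scale of $\gamma$ lies in $I$, and $0$ otherwise. Put
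\[
\err(x,I)=\norm{x}_\infty+\sum_{s\notin I}\norm{x}_{(s)}.
\]
Let $I_1<I_2<\cdots$, $x_i\ge0$ and $a_i\ge0$. Then the finite sums $x=\sum a_ix_i$ and $z=\sum a_iI_ix_i$ satisfy, for $f\in K$,
\begin{equation}\label{eq:profile}
0\le f(x)-f(z)\le\Delta,\quad 0\le\norm{x}-\norm{z}_K\le\Delta,\quad
\Delta:=\sum a_i\err(x_i,I_i).
\end{equation}

Profiles $z_1<\dots<z_{l_j}$ form a \emph{$(C,j)$-sequence} if $\norm{z_i}_K\le C$ and there are integers $j<j_1<\dots<j_{l_j}$ such that $\max\ran z_i\le j_{i+1}$ for $i<l_j$, and $f(z_i)\le C/w_t$ whenever $f\in K_t$ and $t<j_i$.

\begin{lemma}\label{lem:RIS}
Let $(z_i)$ be a $(C,j)$-sequence and $y=(w_j/l_j)\sum_iz_i$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $\norm{y}_K\le2C$, and $f(y)\le2C/w_{\min\{t,j\}}$ whenever $f\in K_t$ and $t\ne j$.
\item If $f(\sum_iz_i)\le2C$ for all $f\in K_j$, then $\norm{y}_K\le2C/w_j$.
\end{enumerate}
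\end{lemma}

\begin{proof}
For an interval $I\subseteq[l_j]$ write $z_I=\sum_{i\in I}z_i$. Let $f\in K_t$. We have
\begin{equation}\label{eq:high}
f(z_I)\le C|I|/w_t+2C.
\end{equation}
This is clear if $t<j_1$. Otherwise let $i_0$ be the last index with $j_{i_0}\le t$. The terms before $i_0$ occupy at most $j_{i_0}\le w_t$ scales, and each scale contributes at most $C/w_t$. The term $i_0$ contributes at most $C$, and each later term at most $C/w_t$.

If $t<j$, write $f=w_t^{-1}\sum_uf_u$. Fewer than $l_t$ of the sets $\ran z_i$ meet two of the sets $\ran f_u$, and each such $z_i$ contributes at most $C/w_t$. Hence there are at most $l_{j-1}$ disjoint intervals $I_u\subseteq I$ with
\begin{equation}\label{eq:low}
f(z_I)\le w_t^{-1}\Big(\sum_u\norm{z_{I_u}}_K+Cl_{j-1}\Big).
\end{equation}

Put $\alpha=C/w_j$ in case (a) and $\alpha=C/w_{j+1}$ in case (b). In both cases $f(z_I)\le\alpha|I|+2C$ if $f$ is a label or belongs to some $K_t$ with $t\ge j$. Since $w_t\ge4$, induction on $q\ge0$ and \eqref{eq:low} give, for all $I$,
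\[
\norm{z_I}_K\le\max\{\alpha,2^{-q}C\}\,|I|+2Cl_{j-1}^{\,q}.
\]
For $q=2^{j+1}$ this reads
\[
\norm{z_I}_K\le\alpha|I|+\frac{2Cl_j}{w_{j+1}l_{j-1}}.
\]
As $w_{j+1}=w_j^2$, we obtain $\norm{y}_K\le\alpha w_j+C/w_j$, which proves both bounds on the norm. For $t<j$, inserting the last display into \eqref{eq:low} gives
\[
f(y)\le w_t^{-1}\big(C+2C/w_j+Cw_jl_{j-1}/l_j\big)\le2C/w_t.
\]
For $t>j$, \eqref{eq:high} gives $f(y)\le C/w_j+2Cw_j/l_j\le2C/w_j$.
\end{proof}

The next lemma is the only place where the coding is used. Roughly, it says that if a template at high scales does not see $x$, then it does not see $Tx$ either.

\begin{lemma}\label{lem:coding}
Let $T$ be a bounded positive operator on $X$, and let $C\ge1$ and $\ep>0$. There is $n\in\NN$ such that $f(Tx)\le\ep$ whenever $0\le x\in c_{00}(\Omega)$, $f\in K$ and a finite interval $I$ satisfy:
\begin{enumerate}[label=(\roman*),leftmargin=*]
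\item $\min I\ge n$ and $\ran f\subseteq I$;
\item $\err(x,I)\le1/n$ and $f(x)\le1/n$;
\item $\norm{x}\le C$, and $g(x)\le C/w_t$ for all $g\in K_t$ with $t\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose not. Then there are triples $(x_i,f_i,I_i)$ with $I_1<I_2<\cdots$ and $f_i(Tx_i)>\ep$ that satisfy (i)--(iii) with $n=2^i$. Let $z_i=I_ix_i$. For any even $j$ we can find, as far out as we wish, a set $D$ of $l_j$ indices such that $(z_i)_{i\in D}$ is a $(C,j)$-sequence.

Fix an odd $p$. Recursively choose even integers $j_u$ and successive sets $D_u$ as above for $j=j_u$, where $u\in[l_p]$ and $\min D_1>l_p$. Let $I'_u$ be the smallest interval containing $\bigcup_{i\in D_u}I_i$, and put
\[
f'_u=\frac1{w_{j_u}}\sum_{i\in D_u}f_i,\qquad y_u=\frac{w_{j_u}}{l_{j_u}}\sum_{i\in D_u}z_i.
\]
We make the choices so that $(I'_u,f'_u,j_u)_u$ is $p$-special. By Lemma~\ref{lem:RIS}(a), $(y_u)$ is a $(2C,p)$-sequence. Moreover $f'_u(y_u)\le1/l_p$.

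Let $g\in K_p$. It is a restriction of $w_p^{-1}\sum_ug_u$ for some $p$-special sequence $(I''_u,g_u,t_u)_u$. Let $u_0$ be the first index at which the two special sequences differ. For $u<u_0$ we have $g_u(\sum_{u'}y_{u'})=f'_u(y_u)\le1/l_p$. For $u\ge u_0$, the injectivity of $\chi$ gives $t_u\ne j_{u'}$ unless $u=u'=u_0$. Apart from that pair, which contributes at most $2C$, Lemma~\ref{lem:RIS}(a) gives $g_u(y_{u'})\le2C/l_p^2$. Therefore
\[
g\Big(\sum_uy_u\Big)\le\frac{1+2C+2C}{w_p}\le4C.
\]
By Lemma~\ref{lem:RIS}(b) and \eqref{eq:profile}, the vector
\[
x=\frac{w_p}{l_p}\sum_u\frac{w_{j_u}}{l_{j_u}}\sum_{i\in D_u}x_i
\]
has norm at most $4C/w_p+2^{-l_p}$. On the other hand, $f=w_p^{-1}\sum_uf'_u$ belongs to $K$, and the positivity of $T$ gives $f(Tx)>\ep$. For large $p$ this contradicts the boundedness of $T$.
\end{proof}

\begin{corollary}\label{cor:single}
Let $T$ be a bounded positive operator on $X$ and $\ep>0$. The following holds for all large $s$. If $\gamma$ is a label of scale $s$, and $W\subseteq\Omega$ is a finite set with $\norm{\one_W}_\gamma\le1$ and $\sum_{s'>s}\norm{\one_W}_{(s')}\le1$, then $\norm{T\one_W}_\gamma\le\ep h_s$.
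\end{corollary}

\begin{proof}
Put $x=\one_W/h_s$ and $I=\{s\}$. By \eqref{eq:negl}, $\norm{x}_{(s)}\le1$ and $\err(x,I)\le2^{-s}$ for $s\ge3$. So $g(x)\le1/w_t+2^{-s}$ for $g\in K_t$, and Lemma~\ref{lem:coding} applies with $C=2$ and $f=\gamma$.
\end{proof}

\subsection{Flat sequences are not complemented}
We first record the usual construction of $\ell_1$-averages (cf.\ \cite{GM}).

\begin{lemma}\label{lem:averages}
Let $z_1<z_2<\cdots$ be nonzero profiles and $N\ge2$. There are nonnegative combinations $z'_1<\dots<z'_N$ of them such that $\norm{z'_u}_K\le2$ and $z=N^{-1}\sum_uz'_u$ satisfies $\norm{z}_K=1$. Moreover, $g(z)\le4/w_t$ whenever $g\in K_t$ and $l_t\le N$.
\end{lemma}

\begin{proof}
Assume that $\norm{z_i}_K=1$. If there were no such combinations, induction on $q$ would show that any $N^q$ consecutive terms have a sum of norm at most $(N/2)^q$. Take an even $j$ with $l_{j-1}\ge N$, and $q=2^j+1$. Then $N^q\le l_j$, so by (K2) such a sum has norm at least $N^q/w_j>(N/2)^q$, a contradiction.

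If $g=w_t^{-1}\sum_ig_i$, there are at most $N+l_t$ pairs $(i,u)$ for which $\ran g_i$ meets $\ran z'_u$. Hence $g(z)\le2(N+l_t)/(Nw_t)$.
\end{proof}

Suppose that $(y_i)$ is a normalized sequence of finitely supported vectors with $\norm{y_i}_\infty\to0$. By \eqref{eq:negl}, after passing to a subsequence there are intervals $I_1<I_2<\cdots$ such that
\begin{equation}\label{eq:flat}
\err(y_i,I_i)\le2^{-i},\quad\text{and hence}\quad\norm{I_iy_i}_K\ge1/2.
\end{equation}

\begin{proposition}\label{prop:noflat}
Let $(y_i)$ be a normalized sequence of nonnegative vectors in $X$ with disjoint finite supports and $\norm{y_i}_\infty\to0$. Let $y_i^*\ge0$ be supported on $\supp y_i$, with $y_i^*(y_i)=1$. Then $Px=\sum_iy_i^*(x)y_i$ does not define a bounded operator on $X$.
\end{proposition}

\begin{proof}
Suppose that $P$ is bounded. We may assume \eqref{eq:flat}. Let $n$ be given by Lemma~\ref{lem:coding} for $T=P$, $C=5$ and $\ep=1/30$. Choose $i_0\ge n$ with $3\cdot2^{-i_0}\le1/w_n$.

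Lemma~\ref{lem:averages}, with $N=l_n$, gives a profile $z=\sum_{i>i_0}a_iI_iy_i$ of norm $1$, where $0\le a_i\le2$. Put $y=\sum a_iy_i$, and let $I$ be the smallest interval containing the $I_i$ with $a_i>0$. By \eqref{eq:profile}, $\norm{y}\le2$, $\err(y,I)\le1/n$, and $g(y)\le5/w_t$ for $g\in K_t$ and $t\le n$. Pick $f=\sum_sc_s\gamma_s\in K$ with $f(z)\ge1/2$ such that each of its scales $s$ lies in an interval $I_{i(s)}\subseteq I$. Write $\gamma_s=(s,k_s,B_s)$.

For each of these scales put
\[
Y_s=\{\xi\colon 2^{-s}/h_s\le y(\xi)\le2/h_{s-1}\}.
\]
A point belongs to at most two of the sets $Y_s$. The points where $y<2^{-s}/h_s$ contribute at most $2^{-s}$ to any label of scale $s$. So do the points where $y>2/h_{s-1}$, by \eqref{eq:light} and \eqref{eq:negl}. Since $\norm{\one_{Y_s}}\le2^{s+1}h_s<h_{s+1}$, we can apply Corollary~\ref{cor:pieces} to $Y_s$ with parameter $s+1$ and $j=k_s$. Say that $\xi$ has the \emph{tag} $(s,v)$ if it has position $v$ with respect to the $k_s$-pieces of $Y_s$. Each point has at most two tags.

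Mark each pair $(s,v)$ independently with probability $1/2$. Let $x$ be obtained from $y$ by deleting the points that have a marked tag. Let $f'$ be the restriction of $f$ in which $B_s$ is replaced by $B_s'=\{v\in B_s\colon(s,v)\text{ is marked}\}$. For $Q\in\QQ_{k_s}$, at most $d_{s+1}$ points of $Q(B'_s)\cap Y_s$ survive in $x$. Hence
\[
f'(x)\le\sum_{s>i_0}3\cdot2^{-s}\le1/n.
\]
As $0\le x\le y$, Lemma~\ref{lem:coding} gives $f'(Px)\le1/30$ for every outcome.

We now estimate $f'(Px)$ from below. Fix $s$ and let $i=i(s)$. Let $\pi(s,v)$ be the mass that the probability $y_i^*y_i$ gives to the points with tag $(s,v)$, so that $\sum_v\pi(s,v)\le1$. If a point does not have the tag $(s,v)$, then with probability at least $1/8$ it survives and $(s,v)$ is marked. Thus
\[
\Ex\big(\one_{\{v\in B'_s\}}\,y_i^*(x)\big)\ge\frac{a_i}8\,(1-\pi(s,v)),\qquad v\in B_s.
\]
Choose $Q_s\in\QQ_{k_s}$ at which $\norm{y_i}_{\gamma_s}$ is attained. Since $Px\ge y_i^*(x)y_i$ and $a_iy_i\le1$,
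\begin{align*}
\Ex f'(Px)&\ge\frac18\sum_sc_s\frac{h_s}{\nu_{k_s,s}}\sum_{v\in B_s}a_{i(s)}\,y_{i(s)}(Q_s(v))\,(1-\pi(s,v))\\
&\ge\frac18\Big(f(z)-\sum_{s>i_0}2^{-s}\Big)\ge\frac1{20}.
\end{align*}
This contradiction proves the result.
\end{proof}

\section{Complemented unconditional basic sequences}\label{sect:complemented}
\noindent
For a scalar function $x$ on $\Omega$, let $\norm{x}$ and $\norm{x}_*$ be the suprema of the norms of its finite restrictions in $X$ and in $X^*$, respectively. We state the main result of this section in a form that applies to both $X$ and $X^*$.

\begin{theorem}\label{thm:embed}
Let $F$ be a sequence space on a countable set $\MM$ whose unit vectors form a normalized $1$-unconditional basis. Suppose that there are scalar functions $u_m$ and $u_m^*$ on $\Omega$ and a constant $C\ge1$ such that $\sum_\xi u_m(\xi)u_m^*(\xi)=1$ for all $m\in\MM$, and
\[
\Big\lVert\sum_ma_mu_m\Big\rVert\le C\norm{a}_F,\qquad
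\Big\lVert\sum_ma_mu_m^*\Big\rVert_*\le C\norm{a}_{F^*}
\]
for all $a\in c_{00}(\MM)$. Then the unit vector basis of $F$ embeds in $\EE$.
\end{theorem}

The theorem is the combination of Propositions~\ref{prop:reduction} and~\ref{prop:gluing} below.

\subsection{Reduction to averaging projections}

\begin{definition}
An \emph{averaging system} is a family $(A_m,\mu_m)_{m\in\MM}$ of pairwise disjoint finite sets $A_m\subseteq\Omega$, called \emph{blocks}, and probabilities $\mu_m$ on $A_m$, such that for some $\lambda\ge1$ we have $\norm{\one_{A_m}}\le\lambda$ for all $m$, and
\[
Px=\sum_m\mu_m(x)\one_{A_m}
\]
defines an operator on $X$ of norm at most $\lambda$.
\end{definition}

\begin{proposition}\label{prop:reduction}
Under the hypotheses of Theorem~\ref{thm:embed}, the basis of $F$ is equivalent to $(\one_{A_m})_{m\in\MM}$ for some averaging system.
\end{proposition}

\begin{proof}
Khintchine's inequality, applied pointwise, gives
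\begin{equation}\label{eq:square}
\Big\lVert\Big(\sum_m|a_mu_m|^2\Big)^{1/2}\Big\rVert\le2C\norm{a}_F,\quad
\Big\lVert\Big(\sum_m|a_mu_m^*|^2\Big)^{1/2}\Big\rVert_*\le2C\norm{a}_{F^*}.
\end{equation}
Note also that $|u_m|\le C$ and $|u_m^*|\le C$.

We claim that there is $\eta>0$ such that $\sum_{|u_m|<\eta}|u_mu_m^*|\le1/2$ for all $m$. Suppose not. For a fixed $m$ this sum tends to $0$ with $\eta$, and a fixed finite set $D$ contributes at most $C\eta|D|$ to it. So we can choose distinct indices $m_i$ and disjoint finite sets $D_i$ with $0<|u_{m_i}|\le1/i$ on $D_i$ and $\sum_{D_i}|u_{m_i}u_{m_i}^*|\ge1/4$. Put $y_i=|u_{m_i}|\one_{D_i}$ and $y_i^*=|u_{m_i}^*|\one_{D_i}$. Then $1/(4C)\le\norm{y_i}\le C$. By \eqref{eq:square} and duality, $x\mapsto\sum_iy_i^*(x)y_i$ is bounded on $X$. After normalization this contradicts Proposition~\ref{prop:noflat}.

Hence there are finite sets $D_m$ with
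\[
|u_m|\ge\eta\ \text{ on }D_m,\qquad\sum_{D_m}|u_m^*|\ge\frac1{3C},\qquad\norm{\one_{D_m}}\le\frac C\eta.
\]
Suppose that a point lies in $D_m$ for all $m$ in a set $S$ with $|S|=n$. Evaluating at that point gives $\norm{a}_F\ge(\eta/C)\norm{a}_1$ for $a$ supported on $S$, so $\norm{\one_S}_{F^*}\le C/\eta$. Let $D=\bigcup_{m\in S}D_m$. By \eqref{eq:square} and Lemma~\ref{lem:growth}(b),
\[
\frac n{3C}\le\sqrt n\sum_{\xi\in D}\Big(\sum_{m\in S}|u_m^*(\xi)|^2\Big)^{1/2}
\le\frac{2C^2\sqrt n}{\eta}\norm{\one_D}=O(n^{7/10}).
\]
So there is $N$ such that no point lies in more than $N$ of the sets $D_m$.

Identify $\Omega$ with $N$ copies of itself, and place the different occurrences of each point in different copies. This turns the sets $D_m$ into disjoint sets $A_m$. Let $\mu_m$ be the probability on $A_m$ proportional to $|u_m^*|$. By \eqref{eq:square}, the map $a\mapsto\sum a_m\one_{A_m}$ is bounded from $F$ to $X$, and the map $x\mapsto(\mu_m(x))_m$ is bounded from $X$ to $F$. The second is a left inverse of the first, and the result follows.
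\end{proof}

\subsection{Averaging projections respect positions}
For the rest of the section we fix an averaging system. Let $A=\bigcup_mA_m$, and write $\mu_\xi=\mu_m$ for $\xi\in A_m$. Choose $s_1\ge1$ with $h_{s_1}>\lambda$. By \eqref{eq:light},
\begin{equation}\label{eq:block}
|A_m\cap Q|\le\nu_{k,s_1},\qquad Q\in\QQ_k,\ k\ge s_1+2.
\end{equation}
Put $\ep=1/100$ and $\tau=\ep/(400\lambda)$, and choose $\Lambda\in\NN$ with $2^{-\tau\Lambda}\le\ep/4$.

Let $R\in\QQ_k$, and let $q$ be a subprobability on $\QQ_k$. We say that $v\in E_k$ with $R(v)\in A$ is \emph{tempered} for $(R,q)$ if
\begin{equation}\label{eq:tempered}
\mu_{R(v)}(W)\le\ep+\Lambda\,q\{R'\colon R'(v)\in W\}\qquad\text{for all }W\subseteq\Omega.
\end{equation}
The word is borrowed from a related notion in \cite{CK99}. Let $Y(R,q)$ be the set of $v$ with $R(v)\in A$ that are not tempered.

\begin{proposition}\label{prop:tempered}
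There are $s$ and $k_0$ such that, for each $R\in\QQ_k$ with $k\ge k_0$, some subprobability $q$ satisfies $|Y(R,q)|\le N_{k-1}^2\,\nu_{k,s}$.
\end{proposition}

\begin{proof}
Choose $s\ge\max\{5,s_1+2\}$ so that $2^{-s}\le\tau$ and Corollary~\ref{cor:single} holds at scale $s$ for $P$ and $\ep/32$. Choose $k_0\ge s+2$ with $N_{k_0-1}\ge\Lambda$. Fix $k\ge k_0$ and write
\[
r=N_{k-1},\quad\nu=\nu_{k,s},\quad n=r^2\nu,\quad d=d_{s+1}.
\]
For $R\in\QQ_k$ let $A^R$ be the union of the blocks that meet $R$. There are at most $N_k$ of them. So, by \eqref{eq:block}, $A^R$ has at most $\nu_{k',s_1+1}$ points in each cell of level $k'>k$. Fix $k$-pieces $O_{R'}$ of $A^R$, given by Corollary~\ref{cor:pieces} with parameter $s+1$. For $V\subseteq R^{-1}(A)$ put $\mu_V=\sum_{v\in V}\mu_{R(v)}$.

\smallskip
\noindent\emph{Step 1. Let $|V|\le n$ and $\theta\le4$, and let $W\subseteq A^R$ have at most $\theta n$ points in each cell of level $k$. Then}
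\begin{equation}\label{eq:step1a}
\mu_V(W)\le4\lambda(4\theta+2^{-s})\,n.
\end{equation}
\emph{If, in addition, $|W\cap R'(V)|\le d$ for all $R'\in\QQ_k$, then}
\begin{equation}\label{eq:step1b}
\mu_V(W)\le\ep n/8.
\end{equation}

Since $4n\le\nu_{k,s+1}$, Corollary~\ref{cor:pieces} also gives $(k-1)$-pieces of $W$. Select each block that meets $R$ independently with probability $r^{-2}$. Let $W'$ consist of the points $\xi\in W$ in selected blocks such that:
\begin{itemize}[leftmargin=*]
\item the $(k-1)$-piece containing $\xi$, if any, meets no other selected block;
\item if $\xi\in O_{R'}$ with $R'\in\QQ_k$, then at most $4(\theta\nu+\nu_{k,s_1})$ points of $W\cap R'$ lie in selected blocks.
\end{itemize}
Given that the block of $\xi$ is selected, the first condition fails with probability at most $1/r$. By \eqref{eq:block} and Markov's inequality, the second fails with probability at most $1/4$. Hence $\Ex\,\mu_V(W')\ge\mu_V(W)/(2r^2)$.

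Let $k'\ge s+2$. In a cell of level $k'$ the set $W'$ has at most $\nu_{k',s_1}+d\le\nu_{k',s-1}$ points if $k'<k$, at most $4\theta\nu+\nu_{k,s-1}\le17\nu$ points if $k'=k$, and at most $\nu_{k',s-1}$ points if $k'>k$. By \eqref{eq:negl} and \eqref{eq:sandwich},
\[
\sum_{s'>s}\norm{\one_{W'}}_{(s')}\le17\cdot2^{-s}\le1,\qquad
\norm{\one_{W'}}\le(4\theta+2^{-s})h_s.
\]
So for every label $\gamma=(s,k,B)$ with $B\subseteq V$ we have $\norm{P\one_{W'}}_\gamma\le\beta h_s$, where $\beta=\lambda(4\theta+2^{-s})$. Under the additional hypothesis $\norm{\one_{W'}}_\gamma\le1$, and Corollary~\ref{cor:single} lets us take $\beta=\ep/32$. In either case
\[
\mu_B(W')=\sum_{v\in B}P\one_{W'}(R(v))\le\beta\nu.
\]
Let $V'$ be the set of $v\in V$ for which the block of $R(v)$ is selected. It splits into at most $1+|V'|/\nu$ sets $B$ with $|B|\le\nu$, and $\Ex|V'|\le\nu$. As $\mu_V(W')=\mu_{V'}(W')$, we get $\Ex\,\mu_V(W')\le2\beta\nu$. Thus $\mu_V(W)\le4\beta n$, which proves Step 1.

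\smallskip
For $v\in R^{-1}(A)$ define a subprobability $\sigma_v$ on $\QQ_k$ by
\[
\sigma_v(R')=\begin{cases}\mu_{R(v)}(\{R'(v)\})&\text{if }R'(v)\in O_{R'},\\0&\text{otherwise.}\end{cases}
\]
Its mass is the $\mu_{R(v)}$-measure of the points with position $v$.

\smallskip
\noindent\emph{Step 2. Let $|V|\le n$, and suppose that the union $A_V$ of the blocks that meet $R(V)$ has at most $4n$ points in each cell of level $k$. Then}
\begin{equation}\label{eq:step2}
\sum_{v\in V}(1-\norm{\sigma_v}_1)\le\ep n/2.
\end{equation}

Let $V'$ be a uniformly random subset of $V$. Let $W$ consist of the points of $A_V$ that have no position in $V'$. Then $|W\cap R'(V')|\le d$ for all $R'\in\QQ_k$, so $\mu_{V'}(W)\le\ep n/8$ by \eqref{eq:step1b}. If $v\in V$ and $\xi\in A_V$ does not have position $v$, then $v\in V'$ and $\xi\in W$ with probability at least $1/4$. Taking expectations gives \eqref{eq:step2}.

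\smallskip
\noindent\emph{Step 3. The hypothesis on $A_V$ in Step 2 holds whenever $|V|\le n$.}

It suffices to show that a union of at most $n/2$ blocks has fewer than $n$ points in each cell of level $k$. Otherwise take a minimal family of at most $n/2$ blocks for which this fails. By minimality and \eqref{eq:block}, its union has at most $2n$ points in each cell of level $k$. This union contains $R(V)$ for some $R\in\QQ_k$ and some $V$ with $|V|=n$. Step 2 gives $\sum_{v\in V}\norm{\sigma_v}_1>n/2$. But each block contributes at most $1$ to this sum, because a point has at most one position. This is a contradiction.

\smallskip
\noindent\emph{Step 4. The choice of $q$.}
Fix $R\in\QQ_k$. If $\norm{\sigma_v\wedge\Lambda q}_1\ge1-\ep$, then $v$ is tempered for $(R,q)$. Suppose that $|Y(R,q)|>n$ for all $q$. Then we can choose distinct $v_1,\dots,v_n$ such that
\[
\norm{\sigma_{v_i}\wedge\Lambda q_i}_1<1-\ep,\qquad\text{where }q_i=\frac1n\sum_{i'<i}\sigma_{v_{i'}}.
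\]
Let $V=\{v_1,\dots,v_n\}$. Call $i$ a \emph{jump} of $R'$, of mass $\sigma_{v_i}(R')$, if $\sigma_{v_i}(R')>\Lambda q_i(R')$. By \eqref{eq:step2}, the total mass of the jumps of all cells is at least $\ep n/2$.

At each jump $q_i(R')$ grows by a factor of at least $1+\Lambda/n\ge2^{\Lambda/n}$. So the jumps of $R'$ other than the last $\lceil\tau n\rceil$ have total mass at most $2^{-\tau\Lambda}nq_{n+1}(R')$. Let $W$ consist of the points $R'(v_i)$, where $R'\in\QQ_k$ and $i$ is among the last $\lceil\tau n\rceil$ jumps of $R'$. Then
\[
\mu_V(W)\ge\ep n/2-2^{-\tau\Lambda}n\ge\ep n/4.
\]
But $W$ has at most $\lceil\tau n\rceil+d\le2\tau n$ points in each cell of level $k$. So \eqref{eq:step1a} gives $\mu_V(W)\le36\lambda\tau n<\ep n/4$, a contradiction.
\end{proof}

\subsection{From blocks to unit vectors}
By Proposition~\ref{prop:tempered}, $P$ essentially averages over parallel copies of cells. The exceptional points of a cell may, however, fill whole cells of lower level. We must therefore choose a level for each block, and do so consistently along every cell. Steps 1--3 of the next proof make that choice. Step 4 is modeled on the proof of \cite[Theorem 3.2]{CK99}.

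\begin{proposition}\label{prop:gluing}
For every averaging system, $(\one_{A_m})_{m\in\MM}$ embeds in $\EE$.
\end{proposition}

\begin{proof}
Let $s$ and $k_0$ be as in Proposition~\ref{prop:tempered}, and put $\eta=\ep/\Lambda$. Choose $t\ge\max\{k_0,s+2\}$ with $N_t\ge2(1+1/\eta)$. Now let $d=d_t$, and let $\cl$ denote the $t$-closure.

\smallskip
\noindent\emph{Step 1. Cores.}
Going down from the components, we attach to each $R\in\QQ_k$ with $k>t$ a subprobability $q_R$ such that $|Y(R,q_R)|\le N_{k-1}^2\nu_{k,s}$. For a component we use Proposition~\ref{prop:tempered}. For a cell $Re$ we distinguish two cases. If $e$ meets $Y(R,q_R)$ in at most $d$ points, let $q_{Re}$ be the image of $q_R$ under $R'\mapsto R'e$; then
\[
Y(Re,q_{Re})=e^{-1}(Y(R,q_R)).
\]
Otherwise we use Proposition~\ref{prop:tempered} again.

Define increasing subsets of $E_k$ by $Z_0(R)=\cl Y(R,q_R)$ and
\[
Z_{i+1}(R)=\cl\Big(Z_i(R)\cup\big\{v\colon q_R\{R'\colon v\in Z_i(R')\}>\eta\big\}\Big).
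\]
By Markov's inequality, Lemma~\ref{lem:sparse}(c) and induction on $i$,
\begin{equation}\label{eq:Zsize}
|Z_i(R)|\le N_{k-1}^{2i+4}\,\nu_{k,s}\le\nu_{k,s+1},\qquad0\le i\le k.
\end{equation}

We claim that if $k-1>t$, $e\in\HH_k$ and $u\in E_{k-1}$, then
\begin{equation}\label{eq:monotone}
e(u)\notin Z_i(R)\quad\Longrightarrow\quad u\notin Z_i(Re).
\end{equation}
If $e\not\subseteq Z_i(R)$, the set $e^{-1}(Z_i(R))$ has at most $d$ points. It is therefore $t$-closed, and $q_{Re}$ is the image of $q_R$. So it suffices to show that this set contains the set whose closure is $Z_i(Re)$. For $i=0$ this is clear. Let $i\ge1$ and $e(u')\notin Z_i(R)$. By the induction hypothesis, $u'\notin Z_{i-1}(Re)$ and
\[
q_R\{R'\colon u'\in Z_{i-1}(R'e)\}\le q_R\{R'\colon e(u')\in Z_{i-1}(R')\}\le\eta.
\]
This proves \eqref{eq:monotone}.

Define the core of $R\in\QQ_k$ as $G_R=R(E_k\setminus Z_k(R))$ if $k>t$, and $G_R=\emptyset$ otherwise. It matters here that the index of $Z_k(R)$ grows with the level. By \eqref{eq:Zsize} we can apply Lemma~\ref{lem:owner} to $A$ with parameter $t$. If $R\in\QQ_k$ owns the point $R(v)$, we say that this point has \emph{address} $(k,v)$ and \emph{level} $k$. In that case $v$ is tempered for $(R,q_R)$.

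\smallskip
\noindent\emph{Step 2. Each cell has essentially one owner.}
For $Q\in\QQ_j$ with $j>t$, let $Q^*$ be the largest cell $R\succeq Q$ whose core meets $Q$. It exists, since $G_Q\ne\emptyset$. Put $b_j=2\nu_{j,s+1}$. Then
\begin{equation}\label{eq:oneowner}
\text{all but $b_j$ points of $A\cap Q$ are owned by $Q^*$.}
\end{equation}
Indeed, by Lemma~\ref{lem:owner}(i), $Q^*$ owns all but $d$ points of $A\cap Q\cap G_{Q^*}$. If $Q^*=Q$, we conclude by \eqref{eq:Zsize}. Otherwise $Q\preceq Q^*e$ for an edge $e$, and $Q^*e$ meets the core of $Q^*$. As the complement of the core is $t$-closed, at most $d$ points of $Q^*e$ lie outside the core.

\smallskip
\noindent\emph{Step 3. Most blocks have a dominant address.}
Call a point $\xi$ with address $(k,v)$ \emph{anchored} if there is a second address with the following property: the points that have one of these two addresses, or have level greater than $k$, form a set of $\mu_\xi$-measure at least $1-3\ep$. Let $A^0$ be the set of points of $A$ that are not anchored, including those with no address. We claim that
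\begin{equation}\label{eq:anchored}
|A^0\cap Q|\le(1+1/\eta)\,b_j\le\nu_{j,t},\qquad Q\in\QQ_j,\ j>t.
\end{equation}

Write $Q=R\omega$, where $R=Q^*\in\QQ_k$. For $R'\in\QQ_k$ let $D(R')$ be the set of $a\in E_j$ such that $R'\omega(a)$ lies in $A$ and is not owned by $(R'\omega)^*$. By \eqref{eq:oneowner}, $|D(R')|\le b_j$. So, with at most $(1+1/\eta)b_j$ exceptions, a point $\xi=Q(a)\in A$ is owned by $R$ and satisfies
\[
q_R\{R'\colon a\in D(R')\}\le\eta.
\]
We show that such a point is anchored. Let $v=\omega(a)$. Since $v\notin Z_k(R)$, we also have
\[
q_R\{R'\colon v\in Z_{k-1}(R')\}\le\eta.
\]
Let $R'$ lie outside these two families, with $R'(v)\in A$. Then $R'(v)$ is owned by $(R'\omega)^*$. If $\omega$ is empty, this owner is $R'$ or has level greater than $k$. If not, let $e$ be the first edge of $\omega$, and write $v=e(u)$. By \eqref{eq:monotone}, $u\notin Z_{k-1}(R'e)$, which means that $R'(v)$ lies in the core of $R'e$. Hence $(R'\omega)^*\succeq R'e$. In all cases $R'(v)$ has address $(k,v)$ or $(k-1,u)$, or has level greater than $k$. By \eqref{eq:tempered}, the remaining points of $A$ have $\mu_\xi$-measure at most $\ep+2\Lambda\eta=3\ep$. This proves \eqref{eq:anchored}.

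By \eqref{eq:anchored} and \eqref{eq:negl}, every finite subset of $A^0$ has norm at most $2h_t$. Let $\MM_0=\{m\colon\mu_m(A^0)\ge\ep\}$. Applying $P$, we see that the finite sums of the vectors $\one_{A_m}$, $m\in\MM_0$, have norm at most $2\lambda h_t/\ep$. So this family is finite or equivalent to the basis of $c_0$, and it embeds in $\EE$.

Let $m\in\MM_1:=\MM\setminus\MM_0$. Take an anchored point of $A_m$ whose level is as large as possible. The points of $A_m$ of greater level lie in $A^0$, so two addresses together carry $\mu_m$-measure at least $1-4\ep$. Hence some address $(k_m,v_m)$ carries measure at least $1/3$. Define a subprobability $\sigma_m$ on the cells by
\[
\sigma_m(R)=\begin{cases}\mu_m(\{R(v_m)\})&\text{if $R\in\QQ_{k_m}$ owns $R(v_m)$,}\\0&\text{otherwise.}\end{cases}
\]
Then $\norm{\sigma_m}_1\ge1/3$.

\smallskip
\noindent\emph{Step 4. Clusters.}
Put $\delta=1/(64\Lambda)$. Let $\Nt\subseteq\MM_1$ be a maximal set such that $\norm{\sigma_i\wedge\sigma_{i'}}_1<\delta$ for distinct $i,i'\in\Nt$. We claim that, for every cell $R$,
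\begin{equation}\label{eq:overlap}
|\{i\in\Nt\colon\sigma_i(R)>0\}|\le M:=8\Lambda+d/\eta.
\end{equation}

Let $R\in\QQ_k$. If $\sigma_i(R)>0$, then $R$ owns $R(v_i)\in A_i$. So these elements $v_i$ are distinct, and they are tempered for $(R,q_R)$. By Lemma~\ref{lem:owner}, a cell of level $k$ contains at most $d$ points owned by other cells of level $k$. Hence, for all but $d/\eta$ of these indices $i$,
\[
q_R\{R'\colon R'(v_i)\text{ is owned by a cell of level $k$ other than }R'\}\le\eta.
\]
Fix such an $i$ and a family $\mathcal{W}\subseteq\QQ_k$. Applying \eqref{eq:tempered} to the set $\{R'(v_i)\colon R'\in\mathcal{W},\ \sigma_i(R')>0\}$ gives
\[
\sigma_i(\mathcal{W})\le2\ep+\Lambda q_R(\mathcal{W}).
\]
Therefore $\rho_i=\sigma_i\wedge\Lambda q_R$ has mass at least $1/4$. If there were $8\Lambda$ such indices, we would get
\[
\Lambda\ge\Big\lVert\max_i\rho_i\Big\rVert_1\ge\sum_i\norm{\rho_i}_1-\sum_{i<i'}\norm{\rho_i\wedge\rho_{i'}}_1\ge2\Lambda-32\Lambda^2\delta=\frac{3\Lambda}2.
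\]
This proves \eqref{eq:overlap}.

By maximality, for each $m\in\MM_1$ there is $i(m)\in\Nt$ with $\norm{\sigma_m\wedge\sigma_{i(m)}}_1\ge\delta$. In particular $k_{i(m)}=k_m$. Choose distinct components $U_i$ of level $k_i$, $i\in\Nt$, and put
\[
\pi(m)=U_{i(m)}(v_m).
\]
Indices with the same image under $\pi$ have disjointly supported measures $\sigma_m$. So each point has at most $1/\delta$ preimages.

\smallskip
\noindent\emph{Step 5. The equivalence.}
Let $A'_m$ consist of the points $R(v_m)$ with $\sigma_m(R)>0$ and $\sigma_{i(m)}(R)>0$. Then $A'_m\subseteq A_m$ and $\mu_m(A'_m)\ge\delta$. Given $0\le a\in c_{00}(\MM_1)$, put
\[
x=\sum_ma_m\one_{A_m},\qquad x'=\sum_ma_m\one_{A'_m},\qquad y=\sum_ma_m\ee_{\pi(m)}.
\]
For $i\in\Nt$ and $v\in E_{k_i}$,
\[
\delta\,y(U_i(v))\le\sum_R\sigma_i(R)\,x(R(v)).
\]
So on each cell $U_i\omega$ the function $\delta y$ is dominated by an average of the functions $x\circ R\omega$. Hence $\delta\norm{y}_\gamma\le\norm{x}_\gamma$ for every label $\gamma$, and $\delta\norm{y}\le\norm{x}$.

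Conversely, $\delta x\le Px'$, so $\norm{x}\le\lambda\norm{x'}/\delta$. Suppose that $R$ owns $R(v)$ and that $R(v)\in A'_m$. Then $v=v_m$ and $\sigma_{i(m)}(R)>0$. Thus every point $R(v)$ owned by $R$ satisfies
\[
x'(R(v))\le\sum_{i\in\Nt,\ \sigma_i(R)>0}y(U_i(v)).
\]
We apply this with $R=Q^*$, for the cells $Q$ of level greater than $t$. Using \eqref{eq:oneowner}, \eqref{eq:overlap} and \eqref{eq:negl}, we obtain
\[
\norm{x'}_\gamma\le M\norm{y}_\gamma+2^{-s'}\norm{a}_\infty
\]
for every label $\gamma$ of scale $s'>t$. For $s'\le t$ we have $\norm{x'}_\gamma\le h_{s'}\norm{a}_\infty$. Since $\norm{a}_\infty\le\norm{y}$, it follows that $\norm{x'}\le(M+2h_t)\norm{y}$.

Finally, split $\MM_1$ into finitely many sets on which $\pi$ is one-to-one. On each of them $(\one_{A_m})$ is equivalent to $(\ee_{\pi(m)})$. So $(\one_{A_m})_{m\in\MM}$ splits into finitely many subbases that embed in $\EE$, and hence it embeds in $\EE$.
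\end{proof}

\section{Applications and examples}\label{sect:appl}

\subsection{Spaces of genus two}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ be built from an admissible sequence.

(a) Let $(u_m)$ be a normalized complemented unconditional basic sequence in $X$. Let $(u_m^*)$ be its coordinate functionals composed with a bounded projection onto its span. Renorm the span so that $(u_m)$ is $1$-unconditional, and call the resulting sequence space $F$. By Theorem~\ref{thm:embed}, $(u_m)$ embeds in $\EE$. Proposition~\ref{prop:subbases} then gives the stated alternative.

Since $\EE$ is not equivalent to the basis of $c_0$, and $c_0$ has a unique normalized unconditional basis (\cite{LP}), $X$ is not isomorphic to $c_0$. So $X$ has a UTAP unconditional basis and has genus two.

If $\EE$ were not shrinking, there would be a normalized disjoint sequence $y_i\ge0$ and a positive functional $x^*$ with $\inf_ix^*(y_i)>0$. Then $(y_i)$ would be equivalent to the basis of $\ell_1$, and complemented by means of the restrictions of $x^*$ to the sets $\supp y_i$. This contradicts the alternative just proved, because $X$ contains $c_0$.

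(b) Let $(v_m)$ be a normalized complemented unconditional basic sequence in $X^*$, with projecting functionals $v_m^*\in X^{**}$. As $\EE$ is shrinking, these are functions on $\Omega$. Renorm $[v_m]$ as before, and let $F$ be the closed span of the coordinate functionals in $[v_m]^*$. Theorem~\ref{thm:embed} applies with $u_m=v_m^*$ and $u_m^*=v_m$. So the basis of $F$ is equivalent to that of $c_0$ or permutatively equivalent to $\EE$. We pass to the dual bases and conclude as in (a), using the uniqueness of the unconditional basis of $\ell_1$ (\cite{LP}).

(c) Each member of $\IT$ has a natural normalized $1$-unconditional basis with the following property: every finite set $S$ of indices contains a set $S'$ such that
\[
\norm{\one_S}\le|S'|\le\norm{\one_{S'}}^2.
\]
Indeed, in a Hilbert space take $S'=S$. In a $c_0$-sum use a summand in which $\norm{\one_S}$ is attained. In an $\ell_1$-sum take the union of the sets obtained in the summands. So the fundamental function of such a basis is either bounded or at least $\sqrt n$ for infinitely many $n$. By Lemma~\ref{lem:growth}, the basis is not permutatively equivalent to $\EE$. Since $X$ has a UTAP unconditional basis, it is not isomorphic to a member of $\IT$. The dual of a natural basis is again the natural basis of a member of $\IT$, so the same holds for $X^*$.

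It remains to produce a continuum of examples. Put $M_0=32$ and $M_{i+1}=\Phi(M_i)$. For each real $\theta\ge1$ the sequence $N_k^\theta=M_{\lceil\theta k\rceil}$ is admissible. Let $X_\theta$ be the corresponding space and $\varphi_\theta$ the fundamental function of its basis. If $\theta<\theta'$, then $N_k^{\theta'}\ge N_{k+1}^\theta$ for large $k$. By Lemma~\ref{lem:growth}(a),
\[
\frac{\varphi_\theta(N_k^{\theta'})}{\varphi_{\theta'}(N_k^{\theta'})}\ge\frac{h_{k-1}}{2h_{k-2}}\longrightarrow\infty.
\]
So the two bases are not permutatively equivalent. By uniqueness, $X_\theta$ and $X_{\theta'}$ are not isomorphic, and neither are their duals.
\end{proof}

\subsection{Infinite direct sums}

\begin{corollary}\label{cor:sums}
For the spaces $X$ constructed above, neither $c_0(X)$ nor $\ell_1(X^*)$ has a UTAP unconditional basis.
\end{corollary}

\begin{proof}
Normalized indicator functions of components of increasing levels give a sequence $(y_i)$ that satisfies \eqref{eq:flat}. By Lemma~\ref{lem:averages} and \eqref{eq:profile}, for each $N$ there are disjoint nonnegative vectors $x_1,\dots,x_N$ of norm at most $3$ whose sum has norm at least $N$. A positive norming functional $x^*$ for this sum satisfies $x^*(x_u)\ge1/2$ for at least $N/6$ indices $u$. These vectors, together with the restrictions of $x^*$ to their supports, show that $X$ contains the spaces $\ell_1^n$ uniformly complemented.

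Hence $Y=(\bigoplus_n\ell_1^n)_{c_0}$ is isomorphic to a complemented subspace of $c_0(X)$. Since $Y\simeq Y\oplus Y$, we get $c_0(X)\simeq c_0(X)\oplus Y$. The natural basis of $c_0(X)$ has fundamental function $O(n^{1/5})$, whereas that of $c_0(X)\oplus Y$ has fundamental function $n$. So these two bases are not permutatively equivalent. Both are shrinking, and their duals give two such bases of $\ell_1(X^*)$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} describes only those complemented subspaces of $X$ that have an unconditional basis. We do not know whether $X$ has other complemented subspaces of infinite dimension.
\end{remark}

\begin{remark}
The norm of $X$ links different components through the special sequences, and this is what prevents the copies of $\ell_1^n$ in Corollary~\ref{cor:sums} from forming a complemented subspace of $X$. Our method therefore does not decide whether a $c_0$-sum of finite-dimensional spaces that has genus two must be one of the first two spaces in \eqref{eq:four}.
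\end{remark}

\end{document}
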